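# Howe duality in banal characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Howe duality for the $\ell$-modular local theta correspondence, for every dual pair of type I and every banal $\ell$, as conjectured by Trias. The result includes metaplectic and quaternionic pairs, residual characteristic 2, and local fields of odd characteristic. For the split symplectic–orthogonal towers the hypothesis on $\ell$ is optimal.

## 1. Introduction

Let $F$ be a non-archimedean local field of characteristic $\ne2$, with residue field of order $q$ and characteristic $p$. Let $D$ be $F$, a quadratic extension of $F$, or the quaternion division algebra over $F$. Let $W$ be an $\epsilon$-hermitian space and $V$ a $(-\epsilon)$-hermitian space over $D$. Their isometry groups $G=G(W)$ and $H=G(V)$ form a dual pair of type I in $\mathrm{Sp}(W\otimes_DV)$.

Let $R$ be an algebraically closed field of characteristic $\ell\neq p$, and $\psi:F\to R^\times$ a non-trivial smooth character. Trias [T3] constructs the Weil representation $\omega$ over $R$. It is an admissible representation of a central extension of $\mathrm{Sp}(W\otimes V)$ by $R^\times$. For an irreducible genuine representation $\pi$ of the inverse image of $G$, the largest $\pi$-isotypic quotient of $\omega$ is $\pi\otimes\Theta(\pi)$, where
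$$\Theta(\pi)=(\omega\otimes\pi^\vee)_G .$$
Call $\ell$ *banal* if $\ell=0$, or if $\ell$ does not divide the pro-order of any compact subgroup of $G$ or $H$.

**Theorem A.** *Let $\ell$ be banal. For every irreducible $\pi$, the representation $\Theta(\pi)$ has finite length, and its largest semisimple quotient $\theta(\pi)$ is irreducible or zero. The same holds with $G$ and $H$ exchanged. Hence $\dim\mathrm{Hom}_{G\times H}(\omega,\pi\otimes\sigma)\le1$ for irreducible $\pi,\sigma$, and $\theta$ is a bijection between the irreducible representations of the two groups that are quotients of $\omega$.*

**Theorem B.** *Let $\ell\neq p$ be an odd prime and $n\ge1$. Howe duality holds over $R$ for all the pairs $(\mathrm{Sp}_{2a},\mathrm O(b,b))$ with $1\le a,b\le n$ if and only if $\ell\nmid\prod_{i=1}^n(q^{2i}-1)$.*

### Previous results

Over $\mathbb C$, Howe duality for type I pairs is due to Waldspurger [W] for $p\ne2$, and to Gan–Takeda [GT] and Gan–Sun [GS] in general. For type II pairs and banal $\ell$ it is due to Mínguez [M]. Theorem A is conjectured in the introduction of [T1]. The following cases were known.

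* Trias [T3] proves irreducibility for the reduction of a cuspidal first occurrence, when the covers split.
* Trias [T2] proves Howe duality for non-quaternionic pairs and all $\ell$ outside a finite, non-explicit set. He also treats finite length and cuspidal lifts in the banal case.
* Droschl [Dr] proves Howe duality for symplectic–orthogonal and unitary pairs when $\operatorname{char}F=0$ and $\ell$ is *strongly banal*, that is, banal for the doubled group $G(W\oplus W^-)$.

Theorem A removes all these restrictions on $\ell$, on $F$ and on the pair.

### Method

The proofs in [T2, Dr] follow [GT]. They need the theta lift of the trivial representation to the doubled group to be a *quotient* of a degenerate principal series. A banal prime need not be banal for the doubled group, and we use only Rallis's *embedding* of this lift. There are three steps.

1. An averaging formula on the building of $G$ expresses $G$-maps by regularised integrals of matrix coefficients (§§3–4). Its only denominators are volumes of compact subgroups of $G$.
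2. An integer-valued weight adapted to the pair gives a notion of tempered representation in characteristic $\ell$, and reduces the theorem to that case (§5).
3. The remaining difficulty comes from at most two self-dual characters. We treat it by deforming them (§§6–7).

We use neither the MVW involution, nor the conservation relation, nor the composition series of degenerate principal series. So the argument is also a new proof over $\mathbb C$.

Alternating sums of idempotents over a building appear in [SS, MeS, BKV]. The stratification in §3.1 is that of the doubling method [KR]. Reduction by Jacquet modules goes back to [K, M, GT], and non-standard notions of temperedness to [Dat].

## 2. Conventions and standard facts

Except in the proof of Theorem B, $\ell$ is banal. We assume that $W$ and $V$ are not both zero, so $\ell\ne2$. Fix $q^{1/2}\in R$.

We use the same letter for a group and its cover. Representations are smooth, and either genuine or anti-genuine (the centre $R^\times$ acts by $\lambda$ or by $\lambda^{-1}$). Integrals, coinvariants and homology are taken over the linear group, and only for objects on which $R^\times$ acts trivially. After inverting the centre, $\omega^\vee$ is the Weil representation for $\psi^{-1}$. Every statement proved for $\omega$ therefore holds for $\omega^\vee$, and also with $G$ and $H$ exchanged.

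Write $W\pm t$ for $W$ with $t$ hyperbolic planes added or removed. Objects attached to a space that does not exist are zero. Put $\mathrm{GL}_t=\mathrm{GL}_t(D)$, and let $\nu(a)$ be the module of $a$ acting on $D^t$.

Let $P_t\subset G$ be the stabiliser of an isotropic subspace $X_t$ of dimension $t$. Its Levi factor is $\mathrm{GL}_t\times G(W-t)$, and its modulus character is $\delta_t=\nu^{\dim W-t+\kappa}$. Here $\kappa=1,-1,0,\frac12,-\frac12$ when $W$ is symplectic, orthogonal, unitary, quaternionic hermitian, quaternionic skew-hermitian respectively.

The mixed Schrödinger model $\omega=C_c^\infty(V^t)\otimes\omega_{W-t,V}$ identifies the covers along Witt towers. We lift $\mathrm{GL}_t$ to the cover so that it acts in this model by $\nu^{\dim V/2}$ times its linear action. This absorbs the usual twisting characters $\chi_V,\chi_W$.

We write $\times,\rtimes$ for normalised induction and $r_t$ for the normalised Jacquet functor. *Cuspidal* means killed by all $r_t$ with $t\ge1$. A *prefix of degree $t$* of a finite length representation $X$ is an irreducible $\tau$ such that some $\tau\otimes\pi_0$ is a subquotient of $r_tX$. Put
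$$s=s(W,V)=\tfrac12(\dim V-\dim W-\kappa),\qquad \chi_t=\nu^{s+t/2},\qquad \chi_t'=\nu^{-s+t/2}.$$
The last two are characters of $\mathrm{GL}_t$. Exchanging $W$ and $V$ changes $s$ to $-s$.

Let $r$ be the larger of the two Witt indices, and $d\le\infty$ the order of $\nu$. Since $\mathrm{GL}_r$ embeds in $G$ or $H$, banality gives
$$d>r,\qquad\text{and}\qquad \ell>r\ \text{ if }\ell\neq0. \tag{2.1}$$

We use the following standard facts.

**(F1)** Irreducible representations are admissible. Parabolic induction and Jacquet functors are exact and preserve finite length. Let $\iota(a)={}^t\bar a^{-1}$. If the composition factors of $r_tX$ are the $\tau\otimes\pi_0$, those of $r_t(X^\vee)$ are the $(\tau^\iota)^\vee\otimes\pi_0^\vee$ (Casselman duality). By the geometric lemma, $r_t(\tau\rtimes X)$ is glued from the representations
$$(\tau_1\times\tau'\times\tau_3^\iota)\otimes(\tau_2\rtimes\pi'). \tag{2.2}$$
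Here $\tau_1\otimes\tau_2\otimes\tau_3$ and $\tau'\otimes\pi'$ run over the composition factors of Jacquet modules of $\tau$ and $X$, with $\deg\tau_1+\deg\tau'+\deg\tau_3=t$.

**(F2)** For $t\le r$, cuspidal representations of $\mathrm{GL}_t$ split off from all others. Cuspidal support is additive under induction and Jacquet functors. All Ext groups vanish between irreducibles with different cuspidal supports [V, Ch. II], [DHKM, §4].

**(F3)** A product of segment representations is irreducible, and independent of the order of the factors, if the segments are unlinked [MS, §7.3]. We use this for $\eta\times\eta$, where $\eta$ is an unramified character of $\mathrm{GL}_t$ and $2t\le r$. We also use it for $y\times y'$, where $y,y'$ are unramified characters of $D^\times$ with $y'\neq y\nu^{\pm1}$.

**(F4)** (Kudla's filtration.) The Jacquet module $r_t\omega$ for $G$ has a filtration with graded pieces $J^0,\dots,J^t$, from top to bottom, where
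$$J^k=\mathrm{Ind}\big(\chi_{t-k}\otimes C_c^\infty(\mathrm{GL}_k)\otimes\omega_{W-t,V-k}\big).$$
The induction is from the parabolic of type $(t-k,k)$ in $\mathrm{GL}_t$ and from $P_k\subset H$. The two copies of $\mathrm{GL}_k$, suitably identified, act by left and right translation. See [K, Thm 2.8], [MVW, Ch. 3, IV.5], and [T2] for modular coefficients.

For (F1) see [V, Ch. II]. It holds for the metaplectic group too. Indeed, the usual proofs [BZ2] need only that $p$ is invertible in $R$ and that cuspidal representations split off. For $G$, covers included, we prove the latter in Corollary 3.4 without using (F1).

For a parabolic $P$ with Levi factor $L$, Shapiro's lemma gives
$$H_*(G,\mathrm{Ind}_P^G(Z)\otimes X)=H_*(L,Z\otimes r_PX). \tag{2.3}$$
Put $U(X)=(\omega\otimes X)_G$ and $\Theta(X)=U(X^\vee)$. A subscript, as in $U_V$ or $\Theta_V$, indicates the target space. By (F4) for $H$ and (2.3),
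$$r_tU(X)\ \text{ is glued from quotients of }\ \chi'_{t-k}\times U_{V-t}(r_kX),\qquad 0\le k\le t. \tag{2.4}$$
Here $\mathrm{GL}_k$ acts through $r_kX$. The piece $k=0$ is itself a quotient of $r_tU(X)$.

**Definition.** A finite length representation $X$ of $G$ is *non-boundary* if no prefix has the cuspidal support of some $\chi_t^{-1}$, $t\geq1$. It is *strongly non-boundary* if no prefix has the cuspidal support of some $(\chi_i\times\chi'_j)^\vee$, with $i,j\ge0$ and $i+j\ge1$.

Both properties pass to $X^\vee$, by (F1).

## 3. An averaging formula

We treat three situations together. In each, $G$ maps to a cover $\mathbf G$ of the isometry group of a space $\mathbf E$, and $M$ is an admissible representation of $\mathbf G$.

1. $\mathbf E=W\otimes V$ and $M=\omega$. Here $X$ is any non-boundary representation.
2. $\mathbf E=W\oplus W^-$, with the cover coming from the pair $(\mathbf E,V)$, and $G$ acts on the first summand. The representation $M=I$ is induced from the character $\nu^s$ of the Siegel parabolic stabilising the diagonal. Here $X$ is any strongly non-boundary representation.
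3. $\mathbf E=W$, and $M=X$ is irreducible cuspidal.

We do not assume that $\ell$ is banal for $\mathbf G$.

### 3.1. A regularised integral

Let $\bar G$ be the compact space of Lagrangians of $W\oplus W^-$. Taking graphs identifies $G$ with a dense open subset. For $v\in M$ and $v'\in M^\vee$ put $c_{v,v'}(g)=\langle v,gv'\rangle$, $g\in G$.

Let $\mathcal M$ be the span of the functions $\phi\, c_{v,v'}$, with $\phi$ locally constant on $\bar G$. It is stable under left and right translation. It contains the space $\mathcal H$ of locally constant anti-genuine functions with compact support modulo $R^\times$. Via $f\otimes x\mapsto(g\mapsto f(g)gx)$, we view $\mathcal M\otimes X$ as a space of functions $G\to X$. It contains $C_c^\infty(G,X)$.

**Lemma 3.1.** *With $G$ acting on $\mathcal M$ by right translation, $H_*(G,(\mathcal M/\mathcal H)\otimes X)=0$. Hence the Haar integral on $C_c^\infty(G,X)$ has a unique right-invariant extension $\int^*:\mathcal M\otimes X\to X$. It is functorial in $X$, and $v\mapsto\int^*c_{v,v'}(g)gx\,dg$ is a $G$-map $M\to X$.*

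*Proof.* The later assertions follow from the first, the last two by uniqueness. In situation 3 matrix coefficients have compact support, so $\mathcal M=\mathcal H$. Consider situations 1 and 2.

Stratify $\bar G$ by $t=\dim(L\cap W)$. The stratum $t=0$ is $G$, and the stratum $t$ fibres over $G/P_t$ by $L\mapsto L\cap W$. The space $\mathcal M$ is the space of sections of an equivariant sheaf on $\bar G$. By [BZ1, §2], $\mathcal M/\mathcal H$ is therefore glued from the unnormalised inductions from $P_t$ of representations $Y_t$, $t\ge1$. Here $Y_t$ is the space of compactly supported sections over $\Sigma_t=\{L:L\cap W=X_t\}$. It is a quotient of $C_c^\infty(\Sigma_t)\otimes M\otimes M^\vee$. The group $\mathrm{GL}_t$ and the unipotent radical of $P_t$ fix $\Sigma_t$ pointwise, so they act only on $M^\vee$.

Let $\mathbf N_t\subset\mathbf G$ be the unipotent radical of the stabiliser of $X_t\otimes V$ in situation 1, and of $X_t\oplus0$ in situation 2. We claim that $M^\vee$ may be replaced by $(M^\vee)_{\mathbf N_t}$. We must show that $c_{v,nv'-v'}$ vanishes near any $L\in\Sigma_t$, for $n\in\mathbf N_t$.

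Let $g_i\to L$, with Cartan decompositions $g_i=k_ia_ik_i'$. Pass to a subsequence such that $k_i\to k$, $k_i'\to k'$, the first $u$ elementary divisors of $a_i$ tend to $0$, and the others are constant. Then $L\cap W=k'^{-1}X_u$. So $u=t$ and $k'\in P_t$, and therefore $a_ik'nk'^{-1}a_i^{-1}\to1$. By smoothness of $v$, $v'$ and $nv'$, we get $c_{v,nv'-v'}(g_i)=0$ for large $i$. This proves the claim.

We now compute the $\mathrm{GL}_t$-module $\delta_t^{-1/2}(M^\vee)_{\mathbf N_t}$. In situation 1 the coinvariants are given by evaluation at $0$ in the mixed model, so $\mathrm{GL}_t$ acts by $\chi_t$. In situation 2 put $n=\dim W$. By the geometric lemma, the normalised Jacquet module of $I^\vee$ is glued from multiples of
$$\nu^{-s-(n-j)/2}\times\nu^{s-(n-i)/2},\qquad i+j=t,$$
where the factors are characters of $\mathrm{GL}_j$ and $\mathrm{GL}_i$. Passing from the normalisation of $\mathbf G$ to that of $G$ multiplies by $\nu^{n/2}$, and gives $\chi'_j\times\chi_i$.

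By (F2) and the hypothesis on $X$, we get $H_*(\mathrm{GL}_t,\delta_t^{-1/2}Y_t\otimes r_tX)=0$. Now apply (2.3) and Hochschild–Serre. ∎

### 3.2. A matching on the building

Let $r_W$ be the Witt index of $W$. Choose a Witt basis $\mathsf b_{\pm1},\dots,\mathsf b_{\pm r_W}$, with anisotropic complement $W_{\rm an}$. Normalise the valuation by $\mathrm{val}(D^\times)=\mathbb Z$.

By [BT2, §2], the building $\mathfrak B$ of $G$ is a $G$-set of additive norms on $W$. (For $\mathrm O(1,1)$ we take the extended building, a line.) The standard apartment $\mathbb A=\mathbb R^{r_W}$ consists of the norms
$$y\Big(\sum \mathsf b_ix_i+w_0\Big)=\min\big(\mathrm{val}(x_i)+y_i,\ y_{\rm an}(w_0)\big),\qquad y_{-i}=-y_i,$$
where $y_{\rm an}$ is a fixed rational norm on $W_{\rm an}$. Let $o$ be the origin. Any two points lie in a common apartment, so every point is conjugate into $\mathbb A$ under the stabiliser of $o$ [BT1, §7.4].

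For a sufficiently divisible integer $N$, the hyperplanes $y_i\pm y_j\in\frac1N\mathbb Z$ and $2y_i\in\frac1N\mathbb Z$ cut $\mathbb A$ into simplices. Their translates form a locally finite $G$-invariant triangulation of $\mathfrak B$. We call its open simplices *cells*. There are finitely many orbits of cells, and the stabilisers $G_\Delta$ are compact and open.

Identify $\mathbf E$ with a sum of copies of $W$. A point $y\in\mathfrak B$ defines a norm on $\mathbf E$: use $y$ on the copies where $G$ acts, and $o$ on $W^-$. For a large integer $c$ put
$$\mathfrak a_y=\{T\in\mathrm{End}_F\mathbf E: y(Tw)>y(w)+c\text{ for all }w\ne0\},$$
and let $K_y$ be the group of isometries in $1+\mathfrak a_y$. This open pro-$p$ group depends only on the cell $\Delta$ containing $y$, and $gK_\Delta g^{-1}=K_{g\Delta}$.

For large $c$ these groups lift compatibly to the cover. Indeed, the cover is induced from a double cover [T3, §3]. Lift $u\in K_\Delta$ to the square of either preimage of the binomial series $u^{1/2}$. This rule is independent of $\Delta$ and equivariant under conjugation. It is a homomorphism on $K_\Delta$, since it agrees with any splitting over the corresponding group for a suitable smaller $c$. Let $e_\Delta$ be the projector of $M$ onto the finite-dimensional space $M^{K_\Delta}$.

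**Lemma 3.2.** *There is a map $m$ from cells to cells, with $\Delta$ a face of $m(\Delta)$, such that:*

* *(a) $\sum_{m(\Delta)=\Delta'}(-1)^{\dim\Delta}$ equals $1$ if $\Delta'=\{o\}$, and $0$ otherwise;*
* *(b) $e_\Delta v=e_{m(\Delta)}v$ for all $v\in M^{K_o}$;*
* *(c) for each $\Delta$, the function $g\mapsto g^{-1}m(g\Delta)$ extends to a locally constant function on $\bar G$.*

*Proof.* For $\Delta\subset\mathbb A$ let $y$ be its barycentre, and put $\xi_\Delta=(\operatorname{sign}y_i)_i\in\{0,\pm1\}^{r_W}$. Fix $0<\varepsilon<\frac12$ so small that, for every $\Delta$, the points $y-u\xi_\Delta$ with $0<u\le\varepsilon$ lie in a single cell. Call that cell $m(\Delta)$, and put $y'=y-\varepsilon\xi_\Delta$. Note that $\xi_{m(\Delta)}=\xi_\Delta$.

Write $\Lambda_y(a)=\{w\in W:y(w)\ge a\}$. Coordinate by coordinate, one checks that
$$\Lambda_{y'}(a)=\Lambda_y(a+\varepsilon)+\big(\Lambda_y(a-\varepsilon)\cap\Lambda_o(a)\big).$$
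This formula involves no apartment, so it defines $m$ on all of $\mathfrak B$.

(c) The norm $g^{-1}(gy)'$ has lattices
$$\Lambda_y(a+\varepsilon)+\mathrm{pr}_1\big(L\cap(\Lambda_y(a-\varepsilon)\oplus\Lambda_o(a))\big),$$
where $L$ is the graph of $g$. This expression is locally constant in $L\in\bar G$. Up to scaling, only finitely many triples of lattices occur in it as $a$ varies.

(a) We may assume $\Delta'\subset\mathbb A$. The case $\Delta'=\{o\}$ is clear. Suppose that $\xi=\xi_{\Delta'}\ne0$ and that the fibre $m^{-1}(\Delta')$ is non-empty. Then $\xi$ is parallel to $\Delta'$. So $-\xi=\sum c_uu$, summed over the vertices $u$ of $\Delta'$, with $\sum c_u=0$. The set $S=\{u:c_u>0\}$ is non-empty and proper.

Moving the barycentre of a face $\Delta$ slightly in the direction $-\xi$ lands in $\Delta'$ exactly when the vertices omitted by $\Delta$ lie in $S$. For such a face $\xi_\Delta=\xi$, since a coordinate vanishing on $\Delta$ but not on $\Delta'$ would acquire the wrong sign. So the fibre is indexed by the subsets of $S$, and the alternating sum is $0$.

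(b) Put $\xi=\xi_\Delta$, with $\xi_{-i}=-\xi_i$ and $\xi_0=y_0=0$. The weight spaces $\mathbf E_i$ of the diagonal torus split the norms $y$, $y'$ and $o$. A block $T:\mathbf E_j\to\mathbf E_i$ lies in $\mathfrak a_y$ if and only if its operator valuation at $o$, plus $y_i-y_j$, exceeds $c$.

The inequality is strict, so $\mathfrak a_y\subset\mathfrak a_{y'}$. If $\xi_i\ge\xi_j$, then $y_i'-y'_j\le y_i-y_j$, and this block of $\mathfrak a_{y'}$ lies in $\mathfrak a_y$. If $\xi_i<\xi_j$, then $y_i'-y_j'<0$, and the block lies in $\mathfrak a_o$.

An element of $K_{y'}$ has a block triangular factorisation in $1+\mathfrak a_{y'}$ with respect to the cocharacter $\xi$. By uniqueness, the factors are isometries. Thus $K_{y'}=K_y\,(K_{y'}\cap K_o)$, which gives (b). ∎

### 3.3. The formula

**Proposition 3.3.** *Let $M_1\subset M$ be a $\mathbf G$-subrepresentation, $\lambda\in\mathrm{Hom}_G(M_1,X)$, and $S\subset M_1$ a finite set. There are finitely many $v_j'\in M^\vee$ and $x_j\in X$ such that*
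$$\lambda(v)=\sum_j\int^*c_{v,v_j'}(g)\,gx_j\,dg\qquad(v\in S).$$
*In particular, some $G$-map $M\to X$ agrees with $\lambda$ on $S$.*

*Proof.* Choose $c$ so large that $K_o$ fixes $S$. Let $(v_j)$ be a basis of $M_1^{K_\Delta}$, and choose $v_j'\in(M^\vee)^{K_\Delta}$ dual to it. For $v\in M_1$,
$$\lambda(e_{g\Delta}v)=\sum_jc_{v,v_j'}(g)\,g\lambda(v_j).$$
So it suffices to prove, for $v\in S$, that
$$\lambda(v)=\sum_{\Delta\bmod G}\frac{(-1)^{\dim\Delta}}{\mathrm{vol}(G_\Delta)}\int^*\lambda(e_{g\Delta}v)\,dg. \tag{3.1}$$
The volumes are invertible in $R$ because $\ell$ is banal.

Let $\Omega$ be a $G$-set with finitely many orbits and compact open stabilisers. Let $\Phi:\Omega\to X$ be such that each function $g\mapsto\Phi(g\alpha)$ lies in $\mathcal M\otimes X$. Define
$${\sum}^*\Phi=\sum_{\alpha\bmod G}\mathrm{vol}(G_\alpha)^{-1}\int^*\Phi(g\alpha)\,dg .$$
By right invariance of $\int^*$, this does not depend on the representatives. For the same reason it is unchanged if $\Phi$ is summed along the fibres of a $G$-map $\Omega\to\Omega'$ of such sets. If $\Phi$ has finite support, it is the ordinary sum.

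Take for $\Omega$ the set of pairs $(\Delta,\Delta')$ with $\Delta$ a face of $\Delta'$, and
$$\Phi(\Delta,\Delta')=(-1)^{\dim\Delta}\,\mathbf 1_{m(\Delta)=\Delta'}\,\lambda(e_{\Delta'}v).$$
This function is allowed, by Lemma 3.2(c). Summing first over $\Delta'$ gives the right side of (3.1), by (b). Summing first over $\Delta$ gives $\lambda(e_ov)=\lambda(v)$, by (a). ∎

**Corollary 3.4.** *Irreducible cuspidal representations of $G$ are projective and injective.*

*Proof.* Such a $\pi$ has compactly supported coefficients, by Harish-Chandra's criterion, so it is admissible. Apply Proposition 3.3 in situation 3, with $\lambda=\mathrm{id}$ and $S=\{v\}$, $v\ne0$. The integrals are ordinary ones. Given a surjection $Y\to\pi$, lift the $x_j$ to $Y$. The same formula then defines a section. Injectivity follows by applying this to $\pi^\vee$. ∎

## 4. Consequences for theta lifts

The space $\omega\otimes\omega^\vee$ is the Weil representation of the pair $(W\oplus W^-,V)$. Let $\mathrm{tr}:\omega\otimes\omega^\vee\to R$ be the contraction. Then $\varphi\mapsto(\gamma\mapsto\mathrm{tr}(\gamma\varphi))$ defines a map
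$$\mathcal R:=(\omega\otimes\omega^\vee)_H\longrightarrow I.$$
Over $\mathbb C$ the next lemma is due to Rallis [R]; see also [MVW, Ch. 3, IV.7].

**Lemma 4.1.** *This map is injective.*

*Proof.* Use the Schrödinger model $C_c^\infty(\mathrm{Hom}_D(Y,V))$, with $\dim Y=\dim W$. In it, $H$ acts linearly and $\mathrm{tr}$ is evaluation at $0$. Let $\mu(x)$ be the pull-back to $Y$ of the form on $V$. Because of the action of the Siegel unipotent radical, the kernel of the map to $I$ is stable under multiplication by $f\circ\mu$, for any locally constant $f$.

A test function has zero class in the $H$-coinvariants if its restrictions to the fibres of an $H$-invariant continuous map do. So let $\varphi$ be in the kernel, let $Z=\mu^{-1}(B)$, and let $Z_k\subset Z$ be the set of maps of rank $k$. We show that $\varphi|_Z$ has zero class. We may add elements $h\varphi'-\varphi'$ to $\varphi$, and multiply it by $f\circ\mu$ with $f(B)=1$.

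Suppose $\varphi$ vanishes on $Z_j$ for all $j<k$. After such a multiplication, it vanishes on all maps of rank $<k$. Let $Y_0\subset Y$ have codimension $k$. Integration over $\mathrm{Hom}(Y/Y_0,V)$ is a translate of $\mathrm{tr}$ by a partial Fourier transform, so it kills every $(f\circ\mu)\varphi$. On the injective maps $Y/Y_0\to V$, the map $\mu$ is a submersion to the space of forms on $Y/Y_0$. Hence $\varphi$ has integral zero over $\{x\in Z_k:\ker x=Y_0\}$, for the fibre measure.

By Witt's theorem this set is empty or a single $H$-orbit. The fibre measure is $H$-invariant. It is non-zero in $R$, since small balls have volume a power of $p$. It therefore spans the invariant functionals on the orbit. As $Y_0$ was arbitrary, $\varphi|_{Z_k}$ has zero class, and we can modify $\varphi$ to vanish on $Z_k$ too. Conclude by induction on $k$. ∎

**Proposition 4.2.** *Let $\pi$ be irreducible and strongly non-boundary. Let $G$ act on $\mathrm{Hom}_G(\mathcal R,\pi)$ through $\omega^\vee$. Then the smooth part $\mathrm{Hom}_G(\mathcal R,\pi)^\infty$ is $\pi$ or $0$.*

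*Proof.* Elements of $I$ are sections of a line bundle on $\bar G$, and those in $\mathcal R$ have no common zero. So restriction to $G$ identifies $I$ with the space $\mathcal M$ of situation 1, and sends $v\otimes v'$ to $c_{v,v'}$.

Apply Lemma 3.1 to $\omega^\vee$ and $\pi^\vee$, and use $g\mapsto g^{-1}$. This gives $\mathrm{Hom}_G(\mathcal M/\mathcal H,\pi)=0$ for the left action. Hence $\mathrm{Hom}_G(I,\pi)^\infty$ embeds in $\mathrm{Hom}_G(\mathcal H,\pi)^\infty=\pi$.

Let $K$ be a small compact open subgroup of the second copy of $G$. Apply Proposition 3.3 in situation 2 to $\mathcal R\subset I$, and average over $K$. Every element of $\mathrm{Hom}_G(\mathcal R,\pi)^K$ then agrees, on any given finite subset of $\mathcal R^K$, with an element of $\mathrm{Hom}_G(I,\pi)^K$. The latter space is finite-dimensional, so restriction from $I$ to $\mathcal R$ is surjective. ∎

**Proposition 4.3.** *For irreducible $\pi$, the representation $\Theta(\pi)$ has finite length.*

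*Proof.* We follow [K]. By (2.4) and induction on $\dim V$, each $r_t\Theta(\pi)$ with $t\ge1$ has finite length. This bounds the number of non-cuspidal subquotients. Cuspidal subquotients split off, by Corollary 3.4. So it suffices to prove the following: if $\pi\otimes C$ is a quotient of $\omega$, with $C\ne0$ a finite sum of irreducible cuspidals, then $C$ is irreducible.

Suppose $r_t\pi\ne0$ for some $t\geq1$. The map $r_t\omega\to r_t\pi\otimes C$ factors through $J^0$, because the other pieces are parabolically induced for $H$. We may then replace $W$ by $W-t$. So we may assume that $\pi$ is cuspidal.

Then $\pi\otimes C$ is a direct summand of $\omega$, so $\pi^\vee\otimes C^\vee$ is a quotient of $\omega^\vee$. Hence $\pi\otimes\mathrm{End}_H(C)$ embeds in $\mathrm{Hom}_G(\mathcal R,\pi)^\infty$. Proposition 4.2 gives $\mathrm{End}_H(C)=R$. ∎

Write $\Theta'$ for the theta lift defined by $\omega^\vee$.

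**Proposition 4.4.** *On non-boundary representations there is a natural isomorphism $\Theta(X)\cong\Theta'(X^\vee)^\vee$, and the functors $\Theta$ and $U$ are exact.*

*Proof.* Define an $H$-invariant pairing between $\Theta(X)=(\omega\otimes X^\vee)_G$ and $\Theta'(X^\vee)=(\omega^\vee\otimes X)_G$ by
$$(v\otimes x',\,v'\otimes x)\longmapsto\Big\langle\int^*c_{v,v'}(g)gx\,dg,\ x'\Big\rangle .$$
If $\sum v_i\otimes x_i'$ is non-zero in $\Theta(X)$, there is $\lambda\in\mathrm{Hom}_G(\omega,X)$ with $\sum\langle\lambda(v_i),x_i'\rangle\ne0$. By Proposition 3.3, this element is not in the kernel of the pairing. So $\Theta(X)\hookrightarrow\Theta'(X^\vee)^\vee$.

Likewise $\Theta'(X^\vee)\hookrightarrow\Theta(X)^\vee$. The lengths are finite, so both maps are isomorphisms. Finally, $\Theta(X)$ is right exact in $X^\vee$, while $\Theta'(X^\vee)^\vee$ is left exact. ∎

**Corollary 4.5.** *Let $\pi\otimes\sigma$ be an irreducible quotient of $\omega$. If $\pi$ is strongly non-boundary and $\sigma$ is non-boundary, then $\Theta(\sigma)\cong\pi$.*

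*Proof.* We have $\sigma^\vee\hookrightarrow\mathrm{Hom}_G(\omega,\pi)$. By Proposition 4.4 for $H$,
$$0\ne\Theta(\sigma)\cong\mathrm{Hom}_H(\omega^\vee,\sigma^\vee)^\infty\hookrightarrow\mathrm{Hom}_H\big(\omega^\vee,\mathrm{Hom}_G(\omega,\pi)\big)^\infty=\mathrm{Hom}_G(\mathcal R,\pi)^\infty .$$
Apply Proposition 4.2. ∎

## 5. Reduction to tempered representations

For an unramified character $y$ of $D^\times$, put $h(y)=0$ if $y=\nu^{\pm s}$ and $h(y)=1$ otherwise. Define its *weight* by
$$\mathrm{wt}(y)=h(y\nu^{1/2})-h(y\nu^{-1/2}).$$
Give every other cuspidal representation of any $\mathrm{GL}_t$ weight $0$. For irreducible $\tau$, let $\mathrm{wt}(\tau)$ be the sum of the weights over its cuspidal support. Since $h(y^{-1})=h(y)$, we have $\mathrm{wt}(\tau^\vee)=\mathrm{wt}(\tau^\iota)=-\mathrm{wt}(\tau)$.

The support of $\chi_t$ is $\nu^{s+1/2},\dots,\nu^{s+t-1/2}$. The sum telescopes, and similarly for $\chi_t'$:
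$$\mathrm{wt}(\chi_t)=h(\nu^{s+t})\ge0,\qquad\mathrm{wt}(\chi_t')=h(\nu^{-s+t})\ge0. \tag{5.1}$$

Call a finite length representation *tempered* if all its prefixes have weight $\ge0$. This property passes to contragredients. It depends on $\{\nu^{\pm s}\}$, and it is not the usual notion when $R=\mathbb C$.

**Proposition 5.1.** *If $\pi$ is irreducible and tempered, then $\Theta(\pi)$ is tempered. If $\pi$ is irreducible and not tempered, and Theorem A holds for the pairs $(W-a,V-a)$ with $a\ge1$, then $\theta(\pi)$ is irreducible or zero.*

*Proof.* The first assertion follows from (2.4) and (5.1).

For the second, let $(\mu,a)$ be the lexicographic minimum of $(\mathrm{wt}\,\tau,\deg\tau)$ over the prefixes $\tau$ of $\pi$, the empty one included. Then $\mu<0$ and $a\geq1$. By (2.4) and (5.1), the corresponding invariant of any irreducible quotient $\sigma$ of $\Theta(\pi)$ is at least $(\mu,a)$. By symmetry it equals $(\mu,a)$.

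Let $r_a^\mu$ be the direct summand of $r_a$ on which $\mathrm{GL}_a$ has weight $\mu$. It is an exact functor on finite length representations, by (F2). We claim that $r_a^\mu\pi$ is irreducible.

Choose an irreducible quotient $\tau\otimes\pi_0$ of it, so that $\pi\hookrightarrow\tau\rtimes\pi_0$. Consider a term (2.2) of $r_a(\tau\rtimes\pi_0)$. Minimality of $\mu$ gives $\mathrm{wt}(\tau')\ge0$ and $\mathrm{wt}(\tau_3)\le0$. Minimality of $a$ gives $\mathrm{wt}(\tau_1)>\mu$ unless $\tau_1=\tau$. So $r_a^\mu(\tau\rtimes\pi_0)=\tau\otimes\pi_0$, which proves the claim.

Only the piece $k=a$ of (2.4) contributes to $r_a^\mu\Theta(\pi)$. So this module is a quotient of $(\tau^\iota)^\vee\otimes\Theta_{V-a}(\pi_0)$. Suppose that $\Theta(\pi)$ has a quotient $\sigma\oplus\sigma'$, with both summands irreducible. Then $r_a^\mu\sigma$ and $r_a^\mu\sigma'$ are non-zero. So $\Theta_{V-a}(\pi_0)$ has a semisimple quotient of length two, a contradiction. ∎

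## 6. Special characters

For $1\le t\le r$, we have $\nu^t\ne1$ by (2.1). So the character $\nu^{\pm s+t/2}$ of $\mathrm{GL}_t$ has weight zero exactly when $\nu^{t\pm2s}=1$. For each sign there is at most one such $t$, which we call $t^\pm$. When it exists, we call $\eta^\pm=\nu^{\pm s+t^\pm/2}$ a *special character*.

A special character has square $1$, and each proper non-empty initial part of its segment has weight $1$. If one exists, then $\nu^s\ne\nu^{-s}$. If both exist, then
$$t^++t^-=d>r, \tag{6.1}$$
and their cuspidal supports are disjoint.

Call a pair $(W',V')=(W-i,V-j)$, with $i,j\ge0$, *relevant* if $\nu^{s(W',V')}\in\{\nu^s,\nu^{-s}\}$. For such a pair $\ell$ is banal, and temperedness has the same meaning. If $\nu^{s(W',V')}=\nu^{\pm s}$, we say that $\eta^\pm$ is *exceptional for $W'$* and $\eta^\mp$ is *exceptional for $V'$*. Each special character is thus exceptional for exactly one member of the pair.

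Suppose $\eta$ has degree $t$ and is exceptional for the first member of $(W',V')$. Then it is exceptional for the second member of $(W'-t,V')$ and of $(W',V'+t)$, whenever these spaces lie in the allowed range.

For a special $\eta$ of degree $t$, put $\mathsf F X=\eta\rtimes X$. Let $\mathsf EX$ be the summand of $r_tX$ on which $\mathrm{GL}_t$ has the cuspidal support of $\eta$, viewed as a representation of the smaller classical group. We add a subscript $\eta$ when needed. Call $X$ *free* if it is tempered and $\mathsf E_\eta X=0$ for every special $\eta$. All spaces below have Witt index at most $r$.

**Lemma 6.1.** *Let $X$ be tempered and $\eta$ special.*

* *(a) A prefix of $X$ with the cuspidal support of $\eta$ equals $\eta$.*
* *(b) $\mathsf EX$ and $\mathsf FX$ are tempered, and $[\mathsf{EF}X]=2[X]+[\mathsf{FE}X]$ in the Grothendieck group. If $\eta'$ is the other special character, then $\mathsf E_{\eta'}\mathsf F_\eta X=0$.*
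* *(c) Every non-zero subrepresentation or quotient $Z$ of $\mathsf FX$ has $\mathsf EZ\ne0$.*

*Moreover, for a relevant pair, a tempered $X$ is non-boundary unless $\mathsf E_\eta X\neq0$ for a character $\eta$ that is exceptional for its space. If $X$ is free, it is strongly non-boundary.*

*Proof.* (a) Let $y_1,\dots,y_t$ be the segment of $\eta$, with $y_{j+1}=y_j\nu$. The prefix embeds in a product of the $y_j$ in some order. If the order is increasing, the prefix is $\eta$, the unique irreducible subrepresentation of that product.

Otherwise some $y_j$ precedes $y_{j-1}$. Since $t<d$, this is the only linked pair between $\{y_1,\dots,y_{j-1}\}$ and $\{y_j,\dots,y_t\}$. By (F3) we can move all of $y_j,\dots,y_t$ to the front. This gives a prefix of $X$ of weight $-1$, a contradiction.

(b) As $\mathrm{wt}(\eta)=0$, the module $\mathsf EX$ is tempered. In (2.2) for $\eta\rtimes X$, each of $\tau_1,\tau',\tau_3^\iota$ has weight $\ge0$. In a term of weight zero, each of $\tau_1$ and $\tau_3$ is empty or all of $\eta$. This gives temperedness and the formula. As the supports are disjoint, it also gives $[\mathsf E_{\eta'}\mathsf F_\eta X]=[\mathsf F_\eta\mathsf E_{\eta'}X]$, which is zero by (6.1).

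(c) This is Frobenius reciprocity, applied to $\mathsf FX$ and to $(\mathsf FX)^\vee=\mathsf F(X^\vee)$.

Finally, suppose $(\chi_i\times\chi_j')^\vee$ has weight $\ge0$. By (5.1), each factor is empty or special. If $i+j\le r$, they are not both special, by (6.1). ∎

It follows that an irreducible tempered $\pi$ is either free, or embeds in $\mathsf F_\eta^b\pi_0$ with $b\geq1$ and $\pi_0$ irreducible and free. In the second case the other special character is not a prefix of $\pi$.

We shall deform $\eta$. Put $x=(1+z)/(1-z)$, and let $\eta_x$ be the twist of $\eta$ by the unramified character sending $\mathrm{diag}(\varpi_D,1,\dots,1)$ to $x$. It is defined over $\mathcal O=R[z]_{(z)}$ and over each $\mathcal O/z^n$. Replacing $z$ by $-z$ inverts $x$.

**Lemma 6.2.** *Let $(W',V')$ be relevant and $\eta$ special of degree $t$.*

* *(a) For a tempered representation $X$ of $G(W')$ there is a natural exact sequence*
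$$U_{V'-t}(\mathsf EX)\to\mathsf EU_{V'}(X)\to Q\to0 .$$
*Here $Q=U_{V'-t}(X)$ if $\eta$ is exceptional for $V'$, and $Q=0$ otherwise.*
* *(b) Let $X_0$ be a finite length representation of $G(W'-t)$, and work over $\mathcal O/z^n$. If $\eta$ is not exceptional for $W'$, then*
$$U_{V'}(\eta_x\rtimes X_0)\cong\eta_x\rtimes U_{V'-t}(X_0).$$
*In particular $\Theta(\mathsf FX_0)\cong\mathsf F\Theta(X_0)$. If $\eta$ is exceptional for $W'$ and $U_{V'-t}(X_0)=0$, then $U_{V'}(\eta_x\rtimes X_0)\cong U_{V'}(X_0)$.*

*Proof.* (a) A piece of (2.4) with $k<t$ can contribute only if $\chi'_{t-k}$ has weight zero and support inside that of $\eta$. This forces $k=0$ and $\chi'_t=\eta$.

(b) By (2.3), $U(\eta_x\rtimes X_0)$ is the space of coinvariants of $r_t\omega\otimes\eta_x\otimes X_0$ under the Levi factor. Write $\eta=\nu^{u+t/2}$ with $u=\pm s$, and put $s'=s(W',V')$.

Let $j=t-k\geq1$. Apply (2.3) in $\mathrm{GL}_t$. The piece $J^k$ has zero homology in all degrees if the character $\nu^{s'+j/2}\nu^{u+j/2}$ of $\mathrm{GL}_j$ does. By (F2) and $j<d$, this is so unless $\nu^{s'+u+j}=1$. By (2.1), that equality means that $j=t$ and $\eta$ is exceptional for $W'$.

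The coinvariants of the piece $J^t$ are $\eta_x\rtimes U_{V'-t}(X_0)$. In the exceptional case those of $J^0$ are $U_{V'}(X_0)$. Both assertions follow. ∎

**Proposition 6.3.** *Let $(W',V')$ be relevant, and let $\pi$ be irreducible and free with $\sigma=\Theta_{V'}(\pi)\ne0$. Then $\sigma$ is irreducible, and one of the following holds.*

* *(i) $\sigma$ is free, and $\Theta_{W'}(\sigma)=\pi$.*
* *(ii) There is a special $\eta$ of degree $t$, exceptional for $V'$, such that $\mathsf E\sigma=\Theta_{V'-t}(\pi)$ is irreducible and free.*

*Proof.* If $\sigma$ has a free irreducible quotient, apply Corollary 4.5 in both directions to get (i). If it has a free irreducible subrepresentation, then $\sigma^\vee=\Theta'(\pi^\vee)$ has a free irreducible quotient. So $\sigma^\vee$ is irreducible, and (i) holds again.

Suppose neither happens. By Lemma 6.2(a), the only special prefix of $\sigma$ is the character $\eta$ exceptional for $V'$, and $\mathsf E\sigma=\Theta_{V'-t}(\pi)$. The latter representation is free. Indeed, $\eta$ is not exceptional for $V'-t$, and the other special character is excluded by (6.1). By the first case, $\mathsf E\sigma$ is irreducible.

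Every irreducible subrepresentation and every irreducible quotient of $\sigma$ has non-zero image under $\mathsf E$. As $\mathsf E\sigma$ has length one, $\sigma$ is irreducible. ∎

## 7. Induction from a special character

Fix a special $\eta$ of degree $t$. Let $\rho$ be an irreducible free representation. By Lemma 6.1(b), $\mathsf E^b\mathsf F^b\rho$ has $2^bb!$ composition factors, all isomorphic to $\rho$.

A *flip* of $\eta_x\rtimes\rho$ is an $R$-linear endomorphism $A$ that commutes with the group and satisfies $Az=-zA$. Equivalently, it is an intertwining map $\eta_x\rtimes\rho\to\eta_{x^{-1}}\rtimes\rho$ that commutes with $z$. Write $\bar A\in\mathrm{End}(\mathsf F\rho)$ for its reduction modulo $z$.

**Lemma 7.1.** *Over $\mathcal O$ there is a flip $A$ with $\bar A\ne0$. Its square is a scalar $c(z)\in\mathcal O$ with $c(-z)=c(z)$. If $2t\le r$, there is also an $\mathcal O$-linear intertwining map $\eta_x\times\eta_{x^{-1}}\to\eta_{x^{-1}}\times\eta_x$ reducing to the identity.*

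*Proof.* Consider the terms (2.2) of $r_t(\eta_x\rtimes\rho)$. The central element $\varpi_F\in\mathrm{GL}_t$ acts on them with eigenvalues in $R^\times x^{e(\deg\tau_1-\deg\tau_3)}$, where $e=\mathrm{val}(\varpi_F)$. The two extreme exponents occur only for the terms $\eta_{x^{\pm1}}\otimes\rho$. Over $R(z)$ these terms are therefore direct summands, cut out by polynomials in $\varpi_F$.

By Frobenius reciprocity, all $\mathcal O$-linear endomorphisms of $\eta_x\rtimes\rho$ are scalars. After clearing denominators, we also get a non-zero flip. Divide it by the largest possible power of $z$ to obtain $A$. The scalar $A^2$ commutes with $A$, so it is even in $z$.

The same construction works in $\mathrm{GL}_{2t}$. There the reduction is a non-zero scalar by (F3), and we normalise it to $1$. ∎

**Lemma 7.2.** *Suppose that $\eta_x\rtimes\rho$ has an invertible flip over every $\mathcal O/z^n$. Then every irreducible subrepresentation or quotient $\sigma$ of $\mathsf F^b\rho$ satisfies*
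$$\mathrm{length}(\mathsf E^b\sigma)\ge2^{b-1}b!.$$
*If the flips reduce to the identity, then $\mathrm{length}(\mathsf E^b\sigma)\ge2^bb!$, and $\mathsf F^b\rho$ is irreducible.*

*Proof.* The hypotheses pass to $\rho^\vee$ by transposition, so it suffices to prove the bounds for subrepresentations. Let $\Gamma$ be the Weyl group of type $D_b$ in the first case and of type $B_b$ in the second. Its order is the asserted bound, and it is invertible in $R$ by (2.1).

Let $C$ be the quotient of $R[z_1,\dots,z_b]$ by the ideal generated by the $\Gamma$-invariants without constant term. By Chevalley's theorem, $C$ is a local complete intersection of dimension $|\Gamma|$ over $R$. So it has a one-dimensional socle. Also $C^\Gamma=R$. Let $\mathfrak m$ be its maximal ideal, and form the free $C$-module
$$Y_C=\eta_{x_1}\times\dots\times\eta_{x_b}\rtimes\rho,\qquad Y_C/\mathfrak mY_C=\mathsf F^b\rho .$$

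Each simple reflection of $\Gamma$ lifts to a semilinear automorphism of the representation $Y_C$ that is the identity modulo $\mathfrak m$:

* For a transposition $(j,j+1)$, use the last part of Lemma 7.1 with $x=(x_j/x_{j+1})^{1/2}$, twisted by $(x_jx_{j+1})^{1/2}$.
* In type $B_b$, use the flip in the last variable for the remaining reflection.
* In type $D_b$, conjugate the lift of $(b-1,b)$ by that flip.

The group of all such lifts of elements of $\Gamma$ is an extension of $\Gamma$. Its kernel has a finite filtration by $R$-vector spaces, so the extension splits. Thus $\Gamma$ acts semilinearly on $Y_C$, and trivially modulo $\mathfrak m$.

Taking invariants in the $\mathfrak m$-adic graded pieces gives $Y_C^\Gamma\cong\mathsf F^b\rho$. By Nakayama's lemma and freeness, $Y_C\cong C\otimes Y_C^\Gamma$. So $Y_C$ is a direct sum of $|\Gamma|$ copies of $\mathsf F^b\rho$, and $\dim\mathrm{Hom}(\sigma,Y_C)\ge|\Gamma|$.

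On the other hand, $Y_C$ is induced from the representation $C\otimes\rho$ of the Levi subgroup, which has the simple socle $\eta^{\otimes b}\otimes\rho$. Frobenius reciprocity gives $\dim\mathrm{Hom}(\sigma,Y_C)\le\mathrm{length}(\mathsf E^b\sigma)$. This proves the bounds.

In the second case $\mathsf E^b$ kills $\mathsf F^b\rho/\sigma$. By the bound for quotients, $\mathsf F^b\rho/\sigma=0$. ∎

**Proposition 7.3.** *Let $(W_0,V_0)$ and $(W_1,V_1)=(W_0+t,V_0+t)$ be relevant, with $\eta$ exceptional for $W_0$. Let $\pi_0$ and $\sigma_0=\Theta_{V_0}(\pi_0)$ be irreducible and free. Then:*

* *(a) $\mathsf F\sigma_0=\sigma^+\oplus\sigma^-$, where $\sigma^+=\Theta_{V_1}(\pi_0)$. We have $\Theta_{W_1}(\sigma^+)=\mathsf F\pi_0$ and $\Theta_{W_1}(\sigma^-)=0$.*
* *(b) The representations $\mathsf F^b\pi_0$ and $\mathsf F^b\sigma^\pm$, $b\ge0$, are irreducible whenever the Witt index of their space is at most $r$.*

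*Proof.* By Lemma 6.2(a) and Proposition 6.3, $\sigma^+=\Theta_{V_1}(\pi_0)$ is irreducible, with $\mathsf E\sigma^+=\sigma_0$. Also $\Theta_{W_0}(\sigma_0)=\pi_0$. Lemma 6.2(a), with the groups exchanged, gives two more facts:

* $\Theta_{W_0-t}(\sigma_0)=0$, since it is a quotient of $\mathsf E\pi_0=0$.
* $\mathsf E\Theta_{W_1}(\sigma^+)\ne0$, since it maps onto $\Theta_{W_0}(\sigma^+)\neq0$.

Put $Y_n=\eta_x\rtimes\sigma_0^\vee$ over $\mathcal O/z^n$, and let $A$ and $c$ be as in Lemma 7.1. The representation $(\sigma^+)^\vee$ embeds in $Y_1=\mathsf F\sigma_0^\vee$.

By Lemma 6.1, the $Y_n$ are non-boundary for the pair $(W_1,V_1)$. So $U=U_{W_1}$ is exact on their subquotients. By Lemma 6.2(b), $U(Y_n)=\eta_x\rtimes\pi_0$ over $\mathcal O/z^n$, and $U_{W_0}(Y_n)\cong\pi_0$. Lemma 6.2(a) therefore gives exact sequences
$$N_n\xrightarrow{\ \beta_n\ }N_n'\longrightarrow\pi_0\longrightarrow0,\qquad N_n=U_{W_0}(\mathsf EY_n),\quad N'_n=\mathsf EU(Y_n).$$
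The maps $\beta_n$ commute with $z$ and $A$. By exactness, $N_1$ and $N_1'$ have length $2$. So the kernel, image and cokernel of $\beta_1$ are irreducible.

Apply the snake lemma to the sequences obtained from $0\to Y_1\xrightarrow{z}Y_2\to Y_1\to0$. All three cokernels have length one, so the connecting map is an isomorphism:
$$\partial:\ker\beta_1\xrightarrow{\ \sim\ }\operatorname{coker}\beta_1,\qquad\partial A=-A\partial. \tag{7.1}$$
The sign comes from $Az=-zA$.

*Step 1: $A$ is invertible.* Suppose not. As $c$ is even, $A^2=0$ on $Y_2$. Then $0\ne\operatorname{im}\bar A\subset\ker\bar A$ and $\operatorname{im}\bar A\cong Y_1/\ker\bar A$. By Lemma 6.1(c), $\mathsf E(\operatorname{im}\bar A)\ne0$. Since $\mathsf EY_1$ has length $2$, the module $Y_1$ has exactly two composition factors not killed by $\mathsf E$, and they are isomorphic. So $(\sigma^+)^\vee$ occurs in $\operatorname{im}\bar A$.

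By exactness and the second fact above, $A$ is non-zero on both $N_1$ and $N_1'$. These have length $2$ and $A^2=0$, so their only $A$-stable irreducible submodules are $AN_1$ and $AN_1'$. Hence $\ker\beta_1=AN_1$ and $\operatorname{im}\beta_1=AN_1'$.

For $y\in N_2$ we then have $\beta_2(y)\in AN_2'+zN_2'$. So
$$\beta_2(Ay)\in zAN_2'=z\cdot\operatorname{im}\beta_1.$$
The reductions of the elements $Ay$ fill $\ker\beta_1$. Thus $\partial=0$, contradicting (7.1).

*Step 2: the decomposition.* Scale $A$ so that $\bar A^2=1$. If $\bar A=\pm1$, Lemma 7.2 gives $\mathrm{length}(\mathsf E\sigma^+)\ge2$, which is false. So $Y_1$ is the sum of two non-zero eigenspaces of $\bar A$. By Lemma 6.1(c), $\mathsf E$ has length one on each of them, and each is irreducible.

Hence $A$ has both eigenvalues $\pm1$ on $N_1$. Let $\zeta$ be its eigenvalue on $\operatorname{im}\beta_1$. It acts by $-\zeta$ on $\ker\beta_1$, and so by $\zeta$ on $\operatorname{coker}\beta_1$, by (7.1). Thus $A=\zeta$ on $N_1'$. The $(-\zeta)$-eigenspace in $U(Y_1)=\mathsf F\pi_0$ is killed by $\mathsf E$, so it is zero by Lemma 6.1(c).

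Therefore $U$ sends one summand of $Y_1$ to $\mathsf F\pi_0$ and kills the other. The first is isomorphic to $(\sigma^+)^\vee$, since $\Theta_{W_1}(\sigma^+)\ne0$. This proves (a).

*Step 3: irreducibility.* The operator $\zeta U(A)$ is a flip of $\eta_x\rtimes\pi_0$ over each $\mathcal O/z^n$, and it reduces to the identity. By Lemma 7.2, $\mathsf F^b\pi_0$ is irreducible.

The transpose of $A$ is an invertible flip for $\sigma_0$. On each summand $\mathsf F^b\sigma^\pm$ of $\mathsf F^{b+1}\sigma_0$, the functor $\mathsf E^{b+1}$ has length $2^b(b+1)!$, by Lemma 6.1(b). By Lemma 7.2, every irreducible subrepresentation and every irreducible quotient of the summand accounts for all of this length. So the summand is irreducible. ∎

## 8. Proofs of the theorems

**Theorem 8.1.** *Let $\pi$ be an irreducible, tempered, non-boundary representation of $G$ with $\Theta(\pi)\ne0$. Then $\Theta(\pi)$ is irreducible, and it determines $\pi$ among such representations.*

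*Proof.* By hypothesis, $\eta^+$ is not a prefix of $\pi$. If $\eta^-$ does not exist, then $\pi$ is free and Proposition 6.3(i) applies.

Otherwise let $\eta=\eta^-$ and $t=t^-$. Embed $\pi\hookrightarrow\mathsf F^b\pi_0$, with $b\ge0$ and $\pi_0$ irreducible and free. By Lemma 6.2(b), $\Theta(\pi)$ is a quotient of $\mathsf F^b\Theta_{V-bt}(\pi_0)$. So $\Theta_{V-bt}(\pi_0)\neq0$, and Proposition 6.3 leaves two cases. When $b=0$ that proposition already gives irreducibility. When $b\ge1$ we use Proposition 7.3.

*Case I: $\sigma_0=\Theta_{V-bt}(\pi_0)$ is irreducible and free.* For $b\geq1$, apply Proposition 7.3 with the groups exchanged. Then
$$\mathsf F^b\pi_0=\mathsf F^{b-1}\pi^+\oplus\mathsf F^{b-1}\pi^-.$$
Both summands are irreducible, and their lifts are $\mathsf F^b\sigma_0$ and $0$. So $\pi=\mathsf F^{b-1}\pi^+$, and $\Theta(\pi)=\mathsf F^b\sigma_0$ is irreducible.

*Case II: $\sigma_0=\Theta_{V-(b+1)t}(\pi_0)$ is irreducible and free.* Then $\mathsf F^b\pi_0$ is irreducible, so it equals $\pi$. Its lift is $\mathsf F^b\sigma^+$, where $\sigma^+=\Theta_{V-bt}(\pi_0)$, and this is irreducible.

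It remains to recover $\pi$ from $\sigma=\Theta(\pi)$. Let $k$ be maximal with $\mathsf E^k\sigma\ne0$. All composition factors of $\mathsf E^k\sigma$ are $\sigma_0$, so $\sigma$ determines $k$ and $\sigma_0$.

In Case I we have $k=b$ and $\Theta_{W-kt}(\sigma_0)=\pi_0\ne0$. In Case II we have $k=b+1$ and $\pi_0=\Theta_{W-(k-1)t}(\sigma_0)$. In that case $\Theta_{W-kt}(\sigma_0)$ is a quotient of $\mathsf E\pi_0=0$. So $\sigma$ determines the case, $b$ and $\pi_0$, and these determine $\pi$. ∎

**Proof of Theorem A.** Finite length is Proposition 4.3. We show that $\theta(\pi)$ is irreducible or zero, by induction on $\dim W+\dim V$. By Proposition 5.1 we may assume that $\pi$ is tempered. By Theorem 8.1 and Lemma 6.1, we may further assume that $\pi\hookrightarrow\eta^+\rtimes\pi_1$, with $\pi_1$ irreducible and tempered.

We claim that the tempered representation $\Theta(\pi)$ of $H$ is non-boundary. This is automatic if $\eta^-$ does not exist. Otherwise $\mathsf E_{\eta^-}\pi=0$ by Lemma 6.1(b), so Lemma 6.2(a) gives
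$$\mathsf E_{\eta^-}\Theta(\pi)=\Theta_{V-t^-}(\pi).$$
For the pair $(W,V-t^-)$, the character $\eta^+$ is not exceptional for $W$. By Lemma 6.2(b), the right side is a quotient of $\eta^+\rtimes\Theta_{V-t^--t^+}(\pi_1)$. This is zero by (6.1), which proves the claim.

Let $\sigma$ be an irreducible quotient of $\Theta(\pi)$. It is tempered and non-boundary, and $\pi$ is a quotient of $\Theta(\sigma)$. By Theorem 8.1 for $H$, we have $\Theta(\sigma)=\pi$, and this determines $\sigma$. The multiplicity of $\sigma$ in $\theta(\pi)$ is
$$\dim\mathrm{Hom}_{G\times H}(\omega,\pi\otimes\sigma)=\dim\mathrm{Hom}_G(\Theta(\sigma),\pi)=1.$$
So $\theta(\pi)=\sigma$. The argument is symmetric in $G$ and $H$, and the remaining assertions follow. ∎

**Proof of Theorem B.** If $\ell\nmid\prod_{i\le n}(q^{2i}-1)$, then $\ell$ is banal for all the pairs in question, and Theorem A applies.

Conversely, suppose $q^{2a}=1$ in $R$ for some $1\le a\le n$. The Weil representation of $\mathrm{Sp}_{2a}\times\mathrm O(1,1)$ is $C_c^\infty(F^{2a})$. The group $\mathrm{Sp}_{2a}$ acts linearly. An element $u\in F^\times=\mathrm{SO}(1,1)$ acts by $\varphi(w)\mapsto|u|^a\varphi(uw)$, and a reflection acts by the symplectic Fourier transform.

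The two functionals $\varphi\mapsto\varphi(0)\pm\int\varphi$ are linearly independent and $\mathrm{Sp}_{2a}$-invariant. Since $|u|^a=|u|^{-a}$, each is an eigenvector for $\mathrm O(1,1)$. So the theta lift of the trivial representation has a semisimple quotient of length two. ∎

If $q\not\equiv1\pmod\ell$, then $\ell$ is banal for $\mathrm O(1,1)$ in this example. So banality for only one member of the pair does not suffice in Theorem A.
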